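\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{lemm}[Theo]{Lemma}
\newtheorem{prop}[Theo]{Proposition}
\theoremstyle{remark}
\newtheorem{Rema}[Theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\DD}{\textnormal D}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[The critical Boussinesq--Navier--Stokes system]{Critical data and the threshold of uniqueness for a Boussinesq--Navier--Stokes system with critical dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the planar Boussinesq system with viscosity $|\DD|$ and no thermal diffusion. We construct global solutions for all data in the critical space $H^1\times L^2$. They are unique if the temperature is bounded or lies in Yudovich's class. Uniqueness fails, without forcing, for a fluid initially at rest and a temperature lying in every $L^r$, $r<\infty$. We also find the exact growth of the $L^r$ norms of the temperature for which weak--strong uniqueness holds.
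\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with the Cauchy problem in $\RR^2$ for
\begin{equation}\label{B}
\left\{\begin{array}{l}
\partial_tv+v\cdot\nabla v+\Lambda v+\nabla p=\theta e_2,\\
\partial_t\theta+v\cdot\nabla\theta=0,\qquad \dv v=0,\\
v_{|t=0}=v^0,\quad\theta_{|t=0}=\theta^0.
\end{array}\right.
\end{equation}
The unknowns are the velocity $v$, the pressure $p$ and the temperature $\theta$. We write $e_2=(0,1)$ and $\Lambda=|\DD|=(-\Delta)^{1/2}$. The system is invariant under $(v,\theta)\mapsto(v,\lambda\theta)(\lambda t,\lambda x)$, so the regularity $H^1\times L^2$ is critical.

If $\Lambda$ is replaced by $-\Delta$, smooth solutions are global \cite{Cha,HL}, and uniqueness holds in the energy space \cite{DP}. For viscosity $\Lambda^\alpha$ and thermal diffusion $\Lambda^\beta$ on the critical line $\alpha+\beta=1$, we refer to \cite{HKR2,JMWZ,LWXY}. System \eqref{B} is an endpoint of this line. Hmidi, Keraani and Rousset \cite{HKR} proved that it has a unique global solution when
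\begin{equation}\label{hkr}
v^0\in H^1\cap\dot W^{1,p}\ \text{ for some }p\in]2,\infty[,\qquad\theta^0\in L^2\cap B^0_{\infty,1}.
\end{equation}
They also constructed weak solutions for $v^0\in H^1$ and $\theta^0\in L^2\cap L^r$, $r>4$, and left their uniqueness open. The space $B^0_{\infty,1}$ contains only bounded continuous functions, and the case of temperature patches is raised in \cite{KX,LXY}. For the model without inertia, Cobb \cite{Cobb} proved well-posedness in $\dot B^0_{2,1}\cap B^0_{\infty,1}$ and discussed the difficulty of bounded data.

By a \emph{solution} we mean a distributional solution that is continuous in time with values in $H^1\times L^2$. For a nondecreasing function $\Theta:[2,\infty[\to[1,\infty[$, let $Y^\Theta$ be the space of functions with $\sup_{p\ge2}\|f\|_{L^p}/\Theta(p)<\infty$. Our first result is the following.

\begin{Theo}\label{T1}
Let $\theta^0\in L^2$ and let $v^0\in H^1$ be divergence-free.
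\begin{enumerate}
\item System \eqref{B} has a global solution $(v,\theta)\in C(\RR_+;H^1\times L^2)$.
\item The solution is unique if $\theta^0\in L^\infty$, and more generally if $\theta^0\in Y^\Theta$ with $\int_2^\infty\frac{dp}{p\,\Theta(p)}=\infty$.
\item If $\theta^0\in Y^\Theta$ with $\int_2^\infty\frac{dp}{\Theta(p)}=\infty$, and some solution satisfies $\nabla v\in L^1([0,T];L^\infty)$, then it is the only solution on $[0,T]$.
\end{enumerate}
\end{Theo}

The second result shows that $L^\infty$ cannot be replaced by any $L^r$, $r<\infty$, in (2), and that the condition on $\Theta$ in (3) is necessary.

\begin{Theo}\label{T2}
Assume that $\int_2^\infty\frac{dp}{\Theta(p)}<\infty$. There is a compactly supported $\theta^0\in Y^\Theta$ such that \eqref{B} has two global solutions with data $(0,\theta^0)$ which do not coincide on any interval $[0,T]$, $T>0$. Both belong to $L^\infty_{\rm loc}(\RR_+;W^{1,r}\times L^r)$ for all $r\in[2,\infty[$, and one of them satisfies $\nabla v\in L^1([0,1];L^\infty)$.
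\end{Theo}

\begin{Rema}
For $r\in[2,\infty]$, uniqueness therefore holds for all data in $H^1\times(L^2\cap L^r)$ if and only if $r=\infty$. The two solutions of Theorem \ref{T2} are limits of solutions with data \eqref{hkr}, so they obey the a priori bounds of the weak solutions of \cite{HKR}. The uniqueness question left open there has a negative answer.
\end{Rema}

\begin{Rema}
One range is not settled here. If $\int\frac{dp}{p\Theta}<\infty$ and $\int\frac{dp}{\Theta}=\infty$, for instance if $\Theta(p)=p$, we prove weak--strong uniqueness, but we do not decide whether all data in $H^1\times Y^\Theta$ have a unique solution.
\end{Rema}

We now describe the proofs. As in \cite{HKR}, we use the unknown $\Gamma=\omega-\cR\theta$, where $\omega=\operatorname{curl}v$ and $\cR=\partial_1/\Lambda$. It solves
\begin{equation}\label{G}
(\partial_t+v\cdot\nabla+\Lambda)\Gamma=[\cR,v\cdot\nabla]\theta .
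\end{equation}
When $\theta$ is only in $L^2$, the energy estimate for \eqref{G} does not close. We replace it by a maximum principle with respect to a frequency cut-off. At the cut-off that maximizes a penalized truncated energy, the higher frequencies are small, and the dissipation absorbs the flux. This is related to the dissipation wavenumber of \cite{CS} and uses frequency envelopes \cite{Tao}. For uniqueness we combine an $H^{-1/2}$ estimate of the velocity with a comparison of flows in the manner of \cite{Loe,CDL}, and with the choice of exponents of Yudovich \cite{Yu}.

In Theorem \ref{T2}, an instability travels from arbitrarily fine scales to a fixed scale in finite time. This scheme was recently carried out for the unforced Euler equations by Coiculescu \cite{Coi}, Choi \cite{Choi}, and Hou, Qin, Song and Zhang \cite{HQSZ}; the forced case is due to Vishik \cite{Vis}. The integral $\int dp/\Theta$ appears in \cite{HQSZ} as the threshold for steady vortex arrays. Keeping all scales quiet by a topological choice of the data is an idea of \cite{Choi}.

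System \eqref{B} has no nonzero steady solution with compactly supported temperature. We use long thin Rayleigh--Taylor layers, which are almost steady and have infinitely many unstable directions. A two-point boundary value problem in time produces a solution in which they all stay quiet. We then turn the finest layer upside down. The ensuing mixing is never described. We only use that an overturning layer releases potential energy, so that the next layer sees a dipole of known sign. The potential energy is also a key tool in \cite{KPY}, and a quantity of fixed sign carries the cascade of \cite{HQSZ2}.

Section \ref{S2} fixes the notation. Sections \ref{S3} and \ref{S4} contain commutator and transport-diffusion estimates. Theorems \ref{T1} and \ref{T2} are proved in Sections \ref{S5} and \ref{S6}. Two technical lemmas are proved in the appendix.

\section{Notations and preliminaries}\label{S2}

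\subsection{Notations}
We write $\|\cdot\|_p$ for the $L^p$ norm and $\la\cdot,\cdot\ra$ for the $L^2$ product. The notation $a\lesssim b$ means $a\le Cb$, with $C$ depending at most on fixed exponents. A constant $C_0$ may also depend on the data or solutions at hand and on the time interval. A dot denotes a time derivative, $\xi^\perp=(-\xi_2,\xi_1)$, and $\mathbb P$ is the Leray projector.

\subsection{Functional spaces}
Fix a smooth even function $\chi$, nonincreasing on $\RR_+$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, such that $\sqrt{1-\chi}$ is smooth. For $q\ge0$ set
$$S_q=\chi(2^{-q}\Lambda),\qquad\Delta_q=S_{q+1}-S_q,\qquad\Delta_{-1}=S_0.$$
All these symbols take values in $[0,1]$. We use Bernstein's inequalities and the embedding $\dot H^{1/2}\hookrightarrow L^4$ freely, and we put $\|f\|_{-1,p}=\|\nabla\Delta^{-1}f\|_p$. If $\mathcal M$ is the maximal operator, then for almost all $x,x'$
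\begin{equation}\label{max}
|f(x)-f(x')|\lesssim|x-x'|\big(\mathcal M\nabla f(x)+\mathcal M\nabla f(x')\big).
\end{equation}
The operator $\mathcal M$ is bounded on $L^p$ for $p>1$, uniformly for $p\ge2$.

\subsection{Solutions}
By \cite{DL}, a divergence-free field in $L^\infty_TH^1$ has a measure-preserving flow $X$. Every solution $\theta\in L^\infty_TL^2$ of the associated transport equation is continuous in $L^2$ and satisfies $\theta(t,X(t,\cdot))=\theta^0$.

We call \emph{regular} the solutions constructed in \cite{HKR} for data \eqref{hkr}. The following facts are in \cite[Section 6]{HKR}. Regular solutions are global and unique, and they are smooth if the data belong to $\bigcap_sH^s$. On bounded sets of data \eqref{hkr}, $\|\nabla v\|_{L^1_TL^\infty}$ is bounded, and the solution map is continuous from $B^0_{2,\infty}\times B^{-1}_{2,\infty}$ to $L^\infty_T(B^0_{2,\infty}\times B^{-1}_{2,\infty})$. In particular, regular solutions are limits of smooth ones.

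\section{Stokes operator and commutators}\label{S3}

Let $\cK f=\Lambda^{-1}\mathbb P(fe_2)$. Its symbol is $\xi_1\xi^\perp/|\xi|^3$, and
$$\cK f=K\star f,\qquad K(x)=\frac{x_2\,x}{2\pi|x|^3},\qquad\operatorname{curl}\cK f=\cR f.$$
Thus $\Gamma$ is the vorticity of $z=v-\cK\theta$. Cutting the kernel at $|x|=r$ and using the Cauchy--Schwarz inequality on the outer part, we get for all $r>0$
\begin{equation}\label{Kinf}
\|\cK f\|_\infty\lesssim r\|f\|_\infty+\|f\|_2\log^{1/2}\big(2+r^{-2}|\supp f|\big).
\end{equation}

\begin{lemm}\label{com}
Let $r,r_1,r_2\in]1,\infty[$ with $\frac1r=\frac1{r_1}+\frac1{r_2}$. Let $\mathcal A$ be a Fourier multiplier whose symbol is homogeneous of degree $0$ and smooth off the origin, or let $\mathcal A=m(2^{-q}\DD)$ with $m\in C_c^\infty$. Then, uniformly in $q$,
$$\|[\mathcal A\partial_j,a]f\|_r\lesssim\|\nabla a\|_{r_1}\|f\|_{r_2}.$$
The same bound holds for $[\mathcal A,a\cdot\nabla]f$ if $a$ is a divergence-free field.
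\end{lemm}

The first case is Calder\'on's theorem \cite{Cal}. The second follows from the convolution formula and $\|a(\cdot-y)-a\|_{r_1}\le|y|\|\nabla a\|_{r_1}$.

\begin{lemm}\label{tri}
Let $a,w\in H^1$ be divergence-free and let $h=(1+\Lambda)^{-1}w$. Then
$$|\la a\cdot\nabla w,h\ra|+|\la w\cdot\nabla a,h\ra|\lesssim\min\big(\|\nabla a\|_2\|w\|_2^2,\ \|\nabla a\|_4\|w\|_2\la w,h\ra^{1/2}\big).$$
\end{lemm}

\begin{proof}
Note that $\|\nabla h\|_2\le\|w\|_2$ and $\|h\|_4^2\lesssim\la w,h\ra$. With $\cR_j=\partial_j/\Lambda$,
$$\la a\cdot\nabla w,h\ra=-\la\Lambda h,a\cdot\nabla h\ra=\tfrac12\sum_j\la\Lambda h,[\cR_j,a_j]\Lambda h\ra,\qquad\la w\cdot\nabla a,h\ra=-\la a,w\cdot\nabla h\ra.$$
The first bound follows from $\dot H^1\hookrightarrow BMO$, the estimate $\|[\cR_j,a_j]\|_{\mathcal L(L^2)}\lesssim\|a\|_{BMO}$ of \cite{CRW}, and the Hardy space estimate $\|w\cdot\nabla h\|_{\mathcal H^1}\lesssim\|w\|_2\|\nabla h\|_2$ of \cite{CLMS}. For the second bound, H\"older's inequality handles $\la w\cdot\nabla a,h\ra$. Lemma \ref{com} handles the commutator, because $\Lambda h=-\sum_k\partial_k\cR_kh$ and $[\cR_j,a_j]\partial_kf=[\cR_j\partial_k,a_j]f-\cR_j(f\partial_ka_j)$.
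\end{proof}

\section{Transport-diffusion estimates}\label{S4}

\begin{prop}\label{Lr}
Let $r\in[2,\infty[$. A regular solution with $M=\|\omega^0\|_r+\|\theta^0\|_r+\|\theta^0\|_{2r}<\infty$ satisfies
$$\|\nabla v\|_{L^\infty_TL^r}+\|\Gamma\|_{L^2_TL^{2r}}+\sup_q2^q\|\Delta_q\Gamma\|_{L^1_TL^r}\le C(r,T,M)\,M,$$
where $C(r,T,M)$ is nondecreasing in $M$.
\end{prop}

\begin{proof}
We may assume that the solution is smooth. The quantity $\int|f|^{r-2}f\Lambda f$ is at least $c\|f\|_{2r}^r$ by \cite{Ju} and the Sobolev embedding. It is at least $c2^q\|f\|_r^r$ if $f=\Delta_q\Gamma$ and $q\ge0$, by \cite{CMZ}. From \eqref{G}, Lemma \ref{com} and Young's inequality,
$$\frac d{dt}\|\Gamma\|_r^r+c\|\Gamma\|_{2r}^r\le C(\|\Gamma\|_{2r}+M)M\|\Gamma\|_r^{r-1}\le\frac c2\|\Gamma\|_{2r}^r+CM^{\frac r{r-1}}\|\Gamma\|_r^r+CM^r.$$
Gronwall's lemma bounds the first two terms of the statement. Applying $\Delta_q$ to \eqref{G} gives, for $q\geq0$,
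\begin{equation}\label{smooth}
2^q\|\Delta_q\Gamma\|_{L^1_TL^r}\lesssim\|\Delta_q\Gamma^0\|_r+\|[\Delta_q,v\cdot\nabla]\Gamma\|_{L^1_TL^r}+\|\Delta_q[\cR,v\cdot\nabla]\theta\|_{L^1_TL^r}.
\end{equation}
By Lemma \ref{com}, the last two terms are at most $C\int_0^T(\|\Gamma\|_{2r}+M)^2dt$.
\end{proof}

The next result measures the effect of inertia on the difference of two solutions. Let $p_0$ be defined by $2/p_0=1.99$.

\begin{prop}\label{zeta}
There are $\varepsilon_0>0$ and $r_0<\infty$ with the following property. Let $(v,\theta)$, $(\tilde v,\tilde\theta)$ be regular solutions with $\|\nabla v\|_r+\|\nabla\tilde v\|_r+\|\tilde\theta\|_r\le\varepsilon_0$ for $t\in[0,1]$ and $r\in[2,r_0]$. Assume that $\rho=\tilde\theta-\theta$ has compact support and zero mean, and that $\zeta=\tilde v-v-\cK\rho$ vanishes at $t=0$. Then for $t\le1$
$$\|\zeta(t)\|_2\le\sup_{s\le t}\|\rho(s)\|_{-1,p_0},\qquad\|\zeta(t)\|_\infty\le\sup_{s\le t}\|\rho(s)\|_{-1,6}.$$
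\end{prop}

\begin{proof}
The evolution operator of $\partial_t+v\cdot\nabla+\Lambda$ contracts every $L^p$ norm \cite{CC}. Following Nash, the energy identity gives
$$\frac d{dt}\|f\|_2^2\le-c\|f\|_4^2\le-c\|f\|_2^3/\|f\|_1.$$
Hence its norm from $L^1$ to $L^2$, between times $s$ and $t$, is $O((t-s)^{-1})$. By duality and interpolation, its norm from $L^a$ to $L^q$ is $O((t-s)^{2/q-2/a})$ for $a\le q$.

With $w=\tilde v-v=\zeta+\cK\rho$ we have
$$(\partial_t+v\cdot\nabla+\Lambda)\zeta+\nabla\pi=F:=-w\cdot\nabla\tilde v+\cK\dv(w\tilde\theta)+[\cK,v\cdot\nabla]\rho,$$
and $\nabla\pi=(1-\mathbb P)(F-\zeta\cdot\nabla v)$. The operator $\cK\dv$ has degree $0$. With $m=\nabla\Delta^{-1}\rho$,
$$\cK\rho=\cK\dv m,\qquad[\cK,v\cdot\nabla]\rho=[\cK\dv,v\cdot\nabla]m-\cK\dv(m\cdot\nabla v).$$
Take $(a,p,q)=(\frac{1+p_0}2,p_0,2)$ or $(4,6,\infty)$. For $r_0$ large, H\"older's inequality and Lemma \ref{com} give
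$$\|F\|_a+\|\nabla\pi\|_a\lesssim\varepsilon_0(\|\zeta\|_q+\|m\|_p).$$
Since $2/a-2/q<1$, Duhamel's formula gives the result for small $\varepsilon_0$.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S5}

\subsection{A priori estimates}
The temperature is rearranged by the flow. We use this through the following lemma, proved in the appendix. Here $f^*$ is the decreasing rearrangement of $|f|$.

\begin{lemm}\label{env}
Given $f_0\in L^2$, there is $(b_q)\in\ell^2$ such that $\|S_qf\|_r\le2^{q(1-2/r)}b_q$ whenever $f^*\le f_0^*$, $q\ge0$ and $r\in\{3,4\}$.
\end{lemm}

\begin{prop}\label{crit}
Let $f_0\in L^2$ and $(a_q)\in\ell^2$. There are $(\beta_q)\in\ell^2$ and, for each $T$, a constant $C_0$ such that every smooth solution with $|\theta^0|\le f_0$ and $\|\Delta_q\Gamma^0\|_2\le a_q$ satisfies
$$\|\Delta_q\Gamma(t)\|_2\le C_0\beta_q\qquad(q\ge-1,\ t\le T).$$
\end{prop}

\begin{proof}
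By convolution with $2^{-|q|/10}$, we find a positive sequence $\beta\in\ell^2$ with $\beta_q\ge a_q$, $2^{-1/10}\le\beta_{q+1}/\beta_q\le2^{1/10}$, and
\begin{equation}\label{thenv}
\|S_q\theta(t)\|_r\le2^{q(1-2/r)}\beta_q,\qquad r=3,4.
\end{equation}
Let $\varepsilon$ be a small absolute constant, and choose $Q_0\geq0$ with $\sum_{q\ge Q_0}\beta_q^2\le\varepsilon^2$. Truncating the values of $\theta$, write $\theta=\theta^a+\theta^b$ with $\|\theta^a\|_4\le C_0$ and $\|\theta^b\|_2\le\varepsilon$. Equation \eqref{G} reads $\la\partial_t\Gamma+\Lambda\Gamma,h\ra=\mathcal N(v,h)$, where for divergence-free $a$
\begin{equation}\label{N}
\mathcal N(a,h)=\la[\cR,a\cdot\nabla]\theta-a\cdot\nabla\Gamma,h\ra=\la\Gamma+\cR\theta,a\cdot\nabla h\ra+\la\theta,a\cdot\nabla\cR h\ra.
\end{equation}

$\bullet$ \emph{The $L^2$ bound.} Set $E_Q=\la S_Q\Gamma,\Gamma\ra$, $g_q=\la\Delta_q\Gamma,\Gamma\ra^{1/2}\ge\|\Delta_q\Gamma\|_2$, and
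$$\Phi(t)=\max_{Q\ge Q_0}\Big(E_Q(t)+\sum_{q\ge Q}\beta_q^2\Big)\ge\|\Gamma(t)\|_2^2.$$
By smoothness, $g_q<\beta_q$ on $[0,T]$ for large $q$, so only finitely many indices compete. Let $Q=Q(t)$ be the smallest maximizer. Then $\Phi$ is Lipschitz and $\dot\Phi=\dot E_Q$ almost everywhere.

Comparing $Q$ with $j+1>Q$ gives $\sum_{q=Q}^jg_q^2\le\sum_{q=Q}^j\beta_q^2$. Hence
\begin{equation}\label{tail}
\sum_{q\ge Q}g_q^2\le\varepsilon^2,\qquad g_j+\beta_j\lesssim2^{(j-Q)/10}\beta_Q\quad(j\ge Q).
\end{equation}
If $Q>Q_0$, comparing with $Q-1$ gives $g_{Q-1}\ge\beta_{Q-1}$. Set $D^2=\la\Lambda S_Q\Gamma,\Gamma\ra+2^{Q_0}$. In all cases $2^{Q/2}\beta_Q\lesssim D$, and therefore
\begin{equation}\label{low}
\|S_{Q+2}\Gamma\|_4+\|\nabla S_Qv\|_4\lesssim D,\qquad\|\nabla S_Q\Gamma\|_3\lesssim2^{5Q/6}D.
\end{equation}

We estimate $\mathcal N(v,S_Q\Gamma)$ by splitting $v=S_Qv+\sum_{j\ge Q}\Delta_jv$. For $a=\Delta_jv$ we use the last expression in \eqref{N}. There $\theta$ may be replaced by $S_{j+3}\theta$. Since $\la S_Q\Gamma,a\cdot\nabla S_Q\Gamma\ra=0$, $\Gamma$ may be replaced by $S_{j+3}(1-S_Q)\Gamma$. H\"older's inequality in $L^3$ and \eqref{thenv}, \eqref{tail}, \eqref{low} give
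$$\sum_{j\ge Q}|\mathcal N(\Delta_jv,S_Q\Gamma)|\lesssim\sum_{j\ge Q}2^{-j/3}2^{(j-Q)/5}\beta_Q^2\,2^{5Q/6}D\lesssim2^{Q/2}\beta_Q^2D\lesssim\varepsilon D^2.$$
For $a=S_Qv$, put $\Gamma'=S_{Q+2}\Gamma$ and $\Psi=(1-S_Q)^{1/2}$. By \eqref{tail}, $\|\Psi\Gamma'\|_2\le\varepsilon$. Lemma \ref{com} gives
$$|\la a\cdot\nabla\Gamma,S_Q\Gamma\ra|=|\la a\cdot\nabla\Gamma',\Psi^2\Gamma'\ra|=|\la[\Psi,a\cdot\nabla]\Gamma',\Psi\Gamma'\ra|\lesssim\varepsilon D^2,$$
$$|\la[\cR,a\cdot\nabla]\theta,S_Q\Gamma\ra|\lesssim D\big(\|\theta^b\|_2\|S_Q\Gamma\|_4+\|\theta^a\|_4\|S_Q\Gamma\|_2\big)\lesssim\varepsilon D^2+C_0D\Phi^{1/2}.$$
For small $\varepsilon$ we obtain $\dot\Phi+D^2\le C_0(1+\Phi)$, whence
\begin{equation}\label{L2}
\sup_{t\le T}\|\Gamma\|_2^2+\int_0^TD^2dt\le C_0.
\end{equation}

$\bullet$ \emph{The envelope.} By \eqref{thenv}, \eqref{tail} and \eqref{low}, $\|\nabla S_qv\|_4\lesssim D+\varepsilon2^{q/2}$ for every $q\ge0$. Let
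$$Y(t)=1+\sup_{s\le t}\sup_q\|\Delta_q\Gamma(s)\|_2/\beta_q.$$
Then $\|S_q\Gamma\|_r+\|S_q\theta\|_r\lesssim2^{q(1-2/r)}\beta_qY$ for $r=3,4$. Take $q\ge0$ and $h=\Delta_q^2\Gamma$. In $\mathcal N(S_qv,h)$ we may apply $S_{q+3}$ to $\Gamma$ and $\theta$, and write the transport term as a commutator with $\Delta_q$. Lemma \ref{com} gives
$$|\mathcal N(S_qv,h)|\lesssim(2^{q/2}D+\varepsilon2^q)\beta_qY\|\Delta_q\Gamma\|_2.$$
For $j\ge q$, H\"older's inequality with exponents $4,3,\frac{12}5$ in \eqref{N} gives
$$|\mathcal N(\Delta_jv,h)|\lesssim2^{-j}(D+\varepsilon2^{j/2})\,2^{j/3}\beta_jY\,2^{7q/6}\|\Delta_q\Gamma\|_2.$$
The sum over $j$ obeys the previous bound, because $\frac1{10}<\frac16$. Thus
$$\frac d{dt}\|\Delta_q\Gamma\|_2+2^q\|\Delta_q\Gamma\|_2\lesssim(\varepsilon2^q+\varepsilon^{-1}D^2)\beta_qY.$$
The block $q=-1$ is controlled by \eqref{L2}. It follows that
$$Y(t)\le C_0+C\varepsilon Y(t)+C\varepsilon^{-1}\int_0^tD^2Y\,ds.$$
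Gronwall's lemma and \eqref{L2} give $Y\le C_0$.
\end{proof}

\subsection{Uniqueness}

\begin{prop}\label{uniq}
Assume that $\int_2^\infty dp/\Theta(p)=\infty$. Let $(v,\theta)$ be a solution on $[0,T]$ with $\theta^0\in Y^\Theta$ and
$$\|\nabla v(t)\|_p\le C_0\Theta(p)+g_p(t),\qquad\|g_p\|_{L^1(0,T)}=o(p)\quad\text{as }p\to\infty.$$
Then it is the only solution on $[0,T]$ with its data.
\end{prop}

\begin{proof}
Let $(\tilde v,\tilde\theta)$ be another solution. Set $w=\tilde v-v$, $h=(1+\Lambda)^{-1}w$ and $y=\la w,h\ra$. Then
$$\tfrac12\dot y+\|w\|_2^2=y-\la\tilde v\cdot\nabla w,h\ra-\la w\cdot\nabla v,h\ra+\la\tilde\theta-\theta,h_2\ra.$$
By continuity in $H^1$, the fields $(1-S_Q)v$ and $(1-S_Q)\tilde v$ are uniformly small in $H^1$ for large $Q$. We apply the first bound of Lemma \ref{tri} to them, and the second to $S_Qv$ and $S_Q\tilde v$. This gives
$$\dot y+\|w\|_2^2\le C_0y+2\la\tilde\theta-\theta,h_2\ra.$$

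Let $X,\tilde X$ be the flows and $d=\|\tilde X-X\|_2$. Since $\|\tilde X-X\|_4\le C_0$, for $p\ge4$
$$\|\tilde X-X\|_{\frac{2p}{p-2}}\le C_0d^{1-4/p}\le C_0(d+e^{-p}).$$
We have $\la\tilde\theta-\theta,h_2\ra=\int\theta^0\,(h_2\circ\tilde X-h_2\circ X)$. By \eqref{max}, with $C_0$ independent of $p$,
$$\la\tilde\theta-\theta,h_2\ra\le C_0\Theta(p)(d+e^{-p})\|w\|_2,\qquad\dot d\le\|w\|_2+C_0(\Theta(p)+g_p)(d+e^{-p}).$$
Hence $Y_p=(d+e^{-p})^2+y/\Theta(p)$ satisfies $\dot Y_p\le C_0(\Theta(p)+g_p)Y_p$.

Let $p_1<p_2<\cdots$ be the powers of $2$ for which $\Theta(p)\le p^2$. The series $\sum p/\Theta(p)$ over all powers of $2$ diverges, and the discarded terms are summable. So $\sum_jp_j/\Theta(p_j)=\infty$. Put $Y=d^2+y\le\Theta(p)Y_p$. For $c$ small and $j$ large, the bound $Y(t_0)\le e^{-2p_j}$ implies
$$Y(t)\le4p_j^2e^{-2p_j+C_0cp_j+o(p_j)}\le e^{-p_j}\le e^{-2p_{j-1}}\qquad\text{for }0\le t-t_0\le cp_j/\Theta(p_j).$$
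Start at $t_0=0$ with $j$ arbitrarily large, and iterate down to a large fixed $j_0$. Since the series diverges, $Y\le e^{-p_{j_0}}$ on $[0,T]$. Letting $j_0\to\infty$ gives $Y=0$.
\end{proof}

Part (3) of Theorem \ref{T1} follows, with $g_p=\|\nabla v\|_2+\|\nabla v\|_\infty$.

\subsection{Existence}

\begin{prop}\label{comp}
Let $(v_j,\theta_j)$ be regular solutions whose data converge in $H^1\times L^2$. Then a subsequence converges in distributions to a global solution with the limiting data.
\end{prop}

\begin{proof}
By approximation we may assume that the solutions are smooth. After extraction, the differences of consecutive data are summable in $H^1\times L^2$. Proposition \ref{crit} then applies with $f_0$ and $(a_q)$ independent of $j$. Together with $\|v_j(t)\|_2\le\|v_j^0\|_2+t\|\theta_j^0\|_2$, it bounds $v_j$ in $L^\infty_TH^1$ and $\partial_tv_j$ in $L^\infty_TH^{-1}$.

Along a subsequence, $v_j$ converges in $C([0,T];L^2_{\rm loc})$ for all $T$, and $\theta_j$ converges weakly. The limit solves \eqref{B}, and both $v$ and $\theta$ are continuous in $L^2$. So each $\Delta_q\Gamma$ is continuous in $L^2$. The bound $\|\Delta_q\Gamma\|_2\le C_0\beta_q$ shows that $\Gamma$, and hence $\omega$, is continuous in $L^2$.
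\end{proof}

Part (1) of Theorem \ref{T1} follows by taking the data $(S_jv^0,S_j\theta^0)$.

Under the hypothesis of part (2), Proposition \ref{Lr} shows that this solution has $\Gamma,\nabla v\in L^2_TL^4$. Then \eqref{smooth} holds with $r=2$. Its right-hand side tends to $0$ as $q\to\infty$, by Lemma \ref{com} and the density of test functions. Thus $c_q=2^q\|\Delta_q\Gamma\|_{L^1_TL^2}\to0$, and
$$\|\nabla z\|_{L^1_TL^p}\lesssim\sum_q2^{-2q/p}c_q=o(p).$$
Since $\|\nabla\cK\theta\|_p\le Cp\|\theta^0\|_p$, Proposition \ref{uniq} applies with $p\,\Theta(p)$ in place of $\Theta(p)$. This proves Theorem \ref{T1}.

\section{Proof of Theorem \ref{T2}}\label{S6}

\subsection{The layers}
For $n\geq1$ set
$$N_n=10^n,\quad\ell_n=e^{-N_n},\quad\kappa_n=\ell_n^{10^{-5}},\quad L_n=\kappa_n^{-20},\quad H_n=N_n^5,$$
$$\tau_n=\sum_{m\ge1}2^{-|n-m|}\frac{N_m}{\Theta(N_m)},\qquad A_n=\frac{N_n}{\tau_n}.$$
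Note that $\ell_{n+1}=\ell_n^{10}$. The hypothesis gives $\sum N_m/\Theta(N_m)<\infty$. Therefore
\begin{equation}\label{An}
\sum_n\tau_n<\infty,\qquad A_n\le\Theta(N_n),\qquad5\le A_{n+1}/A_n\le20.
\end{equation}
We use the indices $n_0\le n\le n_1$, where $n_0$ is large and fixed and $n_1$ will tend to infinity. In particular $1\le A_n\le N_n^2$ and $28\sum_{n\ge n_0}\tau_n<1$.

The symbol $o(1)$ denotes a quantity that tends to $0$ as $n_0\to\infty$, uniformly in $n$, $n_1$ and $t$. When working with the layer $n$ we often omit its index. We write $a\preceq b$ for $a\le N_n^Cb$, with $C$ absolute. Any positive power of $\kappa_n$ absorbs such a loss.

Let $b_-$ and $b_+$ be probability densities on $\RR$, even about $-1$, obtained by rescaling fixed smooth bumps, and supported in $|y_2+1|\le1/H$ and in $H\le|y_2+1|\le2H$ respectively. The model layer is
$$\bar\theta(y)=\chi_L(y_1)g(y_2),\qquad\chi_L=\chi(\cdot/L),\qquad g'=\pi A(b_+-b_-),\qquad g(-\infty)=0.$$
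The function $g$ is compactly supported and odd about $-1$. The unstable interface lies at $y_2=-1$, and $\bar\theta$ is constant on $B(0,0.9)$. Put
$$\Sigma=[-3L,3L]\times[-3H,3H],\qquad\Sigma^*=\Sigma\setminus B(0,\tfrac12).$$

The layers will be slightly strained. Let $G=\operatorname{diag}(e^{-\gamma},e^\gamma)$. In the coordinates $x=c+\ell Gy$, a vector field $a$ becomes $\ell^{-1}G^{-1}a$. The operator $\cK$ becomes the multiplier $\cK_\gamma$ with symbol $e^\gamma\xi_1\xi^\perp/|G^{-1}\xi|^3$. Its vertical component $k_\gamma$ has a nonnegative symbol, and we set
$$|f|_*^2=\la k_\gamma f,f\ra.$$
For $|\gamma|\le\frac1{10}$, $|f|_*$ is comparable to $\|\cK_\gamma f\|_{\dot H^{1/2}}$, and \eqref{Kinf} holds for $\cK_\gamma$. Finally fix a smooth $\psi_0\le0$, supported in $[-\frac14,\frac14]$, with $\int\psi_0=-1$, and let $\psi(y)=\psi_0(y_1)b_-(y_2)$.

The next lemma is proved in the appendix. It expresses that the linearized growth rate is at most $A$, and that $\psi$ almost attains this rate.

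\begin{lemm}\label{layer}
Let $|\gamma|\le\frac1{10}$, and let $f,h$ be bounded with compact support.
\begin{enumerate}
\item[(a)] $\sup_{y_2}\|k_\gamma f(\cdot,y_2)\|_{L^2(\RR)}^2\le\pi^{-1}|f|_*^2$ and $|\la\partial_\gamma k_\gamma f,h\ra|\lesssim|f|_*|h|_*$.
\item[(b)] $\|\cK_\gamma f\|_{L^2(\Sigma)}\preceq|f|_*$. If $\supp f\subset\Sigma$, then $|f|_*\preceq\|f\|_2$.
\item[(c)] $|\bar\theta|_*+\|\cK_\gamma\bar\theta\|_{C^2}\preceq\kappa^5$.
\item[(d)] $|\psi|_*\lesssim1$, $\|k_\gamma\psi\|_{L^1(\Sigma)}+\|\nabla k_\gamma\psi\|_2\preceq1$, and
$$\int\big\|(\partial_2\bar\theta\,k_\gamma\psi+A\psi)(\cdot,y_2)\big\|_{L^2(\RR)}dy_2=o(1).$$
\end{enumerate}
\end{lemm}

\subsection{A solution whose layers stay quiet}
Let $\mathcal B$ be the convex set of families $\phi^0=(\phi_n^0)_{n_0\le n\le n_1}$ such that $\phi_n^0$ is even in $y_1$, supported in $\supp(\chi_Lb_-)$, and $\|\phi^0_n\|_{C^1}\le1$. For $\phi^0\in\mathcal B$, let $(v,\theta)$ be the regular solution with data
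$$v^0=0,\qquad\theta^0=\sum_n\theta_n^0,\qquad\theta_n^0(x)=(\bar\theta_n+\phi_n^0)(x/\ell_n).$$
We have $\|\theta_n^0\|_p\lesssim A_ne^{-N_n/p}$, uniformly in $p$. Splitting the sum at $N_n\approx p$ and using \eqref{An}, we find
\begin{equation}\label{size}
\sum_n\|\theta_n^0\|_p\le C_\Theta\Theta(p),\qquad\sum_n\|\theta_n^0\|_p=o(1)\ \text{ for each fixed }p\in[2,\infty[.
\end{equation}
Proposition \ref{Lr} with $r=8$ then gives $\|\nabla z\|_{L^1([0,2];C^{1/2})}=o(1)$.

Let $\theta_n$ be $\theta^0_n$ transported by $v$, and set
$$u_n=\cK\theta_n,\qquad U_n=z+\sum_{m<n}u_m.$$
By \eqref{Kinf}, $\|u_n\|_\infty\le\ell_n^{0.999}$. Define $c_n$ and $\gamma_n$, both vanishing at $t=0$, by
$$\dot c_n=U_n(t,c_n),\qquad\nabla U_n(t,c_n)=\operatorname{diag}(-\dot\gamma_n,\dot\gamma_n).$$
This is possible because the solution is symmetric about the vertical axis, on which $c_n$ lies. We call $x=c_n+\ell_nG_ny$ the \emph{frame $n$}. Let $\Omega_n(t)$ and $\Omega_n^*(t)$ be the images of $\Sigma_n$ and $\Sigma_n^*$.

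In this frame $\theta_n$ becomes a function $\vartheta_n=\bar\theta_n+\phi_n$, transported by the divergence-free field $V_n=\cK_{\gamma_n}\vartheta_n+B_n$, where
$$B_n=\ell_n^{-1}G_n^{-1}\Big(U_n(x)-U_n(c_n)-(x-c_n)\cdot\nabla U_n(c_n)+\sum_{m>n}u_m(x)\Big).$$
Inside the frame $n$, the objects $k_\gamma$, $\cK_\gamma$ and $|\cdot|_*$ refer to $\gamma=\gamma_n(t)$.

\begin{prop}\label{quiet}
There is $\phi^0\in\mathcal B$, with $\|\phi_n^0\|_{C^{3/2}}\le1$, such that on $[0,1]$ and for all $n$
\begin{gather}
\|\nabla v\|_{L^1_tL^\infty}+\|\dot\gamma_n\|_{L^1_t}=o(1),\qquad\|\nabla U_n\|_{L^1_t\dot C^{1/2}}\le\ell_{n-1}^{-1/2},\label{Q1}\\
\|\nabla\vartheta_n\|_\infty\preceq1,\qquad\|\phi_n\|_\infty+\|V_n\|_{L^1_tL^\infty(\Sigma_n)}\preceq\kappa_n^2,\qquad|\vartheta_n|_*\preceq\kappa_n^4.\label{Q2}
\end{gather}
Moreover $\vartheta_n$ is supported in $\Sigma_n$, while $\phi_n$ and $\nabla\vartheta_n$ are supported in $\Sigma_n^*$. For $m>n$, the set $\Omega_m$ lies within $o(1)\ell_n$ of $c_n$.
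\end{prop}

\begin{proof}
For $\phi^0\in\mathcal B$, let $T^*\in[0,2]$ be the first time at which
$$\Xi(t):=t+\max_n\Big(\kappa_n^{-4}\sup_{s\le t}\|\phi_n(s)\|_2+\kappa_n^{-1/2}\int_0^t\|\nabla u_n\|_\infty ds\Big)\ge2.$$

$\bullet$ \emph{The estimates hold on $[0,T^*]$ if $T^*>0$.} The first part of \eqref{Q1} follows from the definition of $T^*$, and it implies $\|\nabla\vartheta\|_\infty\preceq1$. Interpolation with $\|\phi\|_2\le2\kappa^4$ gives $\|\phi\|_\infty\preceq\kappa^2$ and $\|\phi\|_{C^{1/2}}\preceq\kappa$. Also $|\supp\phi|\preceq L$. We now use \eqref{Kinf} with $r=1$, and the boundedness of $\nabla\cK_\gamma$ on $L^2\cap C^{1/2}$:
\begin{equation}\label{Kphi}
\|\cK_\gamma\phi\|_\infty\preceq\kappa^2,\qquad\|\cK_\gamma\phi\|_{C^{3/2}}\preceq\kappa.
\end{equation}
With Lemma \ref{layer}(c), this gives $\|\nabla u_n\|_\infty+\ell_n^{1/2}\|\nabla u_n\|_{\dot C^{1/2}}\preceq\kappa_n$, and the rest of \eqref{Q1} follows. Hence
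$$\|B_n\|_{L^1_tL^\infty(\Sigma)}\lesssim L_n^{3/2}(\ell_n/\ell_{n-1})^{1/2}+\ell_n^8\le\ell_n^{0.4},$$
which gives the bound on $V_n$.

Consequently, in the frame $n$, particles near $\supp\bar\theta$ move by $o(1)$. This gives the supports. It also shows that the trajectory of the origin stays within $o(1)\ell_n$ of $c_n$ for every $n$, which locates the sets $\Omega_m$. The last bound in \eqref{Q2} follows from Lemma \ref{layer}(b), (c).

$\bullet$ \emph{Choice of the data.} Define
$$(\mathcal T\phi^0)_n=-\pi A\chi_Lb_-\int_0^{T^*}k_\gamma\phi_n\,dt.$$
By \eqref{Kphi}, $\|(\mathcal T\phi^0)_n\|_{C^{3/2}}\le1$. So $\mathcal T$ maps $\mathcal B$ into a compact subset of $\mathcal B$.

The map $\mathcal T$ is continuous. Indeed, for fixed $n_1$ and on $[0,2]$, the functions $\theta_n$ are uniformly Lipschitz with uniformly bounded supports, and $v$ is bounded in $L^1_tC^{3/2}$. By Section \ref{S2} and interpolation, $v$ depends continuously on $\phi^0$ in $L^1_tC^1$, and $\theta_n$ in $L^\infty_tC^{1/2}$. So the frames and $\Xi$ depend continuously on $\phi^0$, uniformly in time. Since $\Xi(t)-t$ is nondecreasing, so does $T^*$.

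By Schauder's theorem, $\mathcal T$ has a fixed point, which we now use. If $T^*$ were $0$, we would have $\phi^0=0$ and $\Xi(0)=0$, which is absurd. So $T^*>0$.

$\bullet$ \emph{The fixed point has $T^*\geq1$.} We have
$$\partial_t\phi=\pi A\chi_L(b_--b_+)k_\gamma\phi-V\cdot\nabla\phi-F,\qquad F=(\cK_\gamma\bar\theta+B)\cdot\nabla\bar\theta+(\cK_\gamma\phi)_1\partial_1\bar\theta.$$
Lemma \ref{layer}(b), (c) and $\|\partial_1\bar\theta\|_\infty\preceq L^{-1}$ give $\|F\|_{L^1_tL^2}\preceq\kappa^5$. By the fixed point equation,
$$\phi(t)=-\pi A\chi_L\Big(b_-\int_t^{T^*}k_\gamma\phi\,ds+b_+\int_0^tk_\gamma\phi\,ds\Big)-\int_0^t(V\cdot\nabla\phi+F)\,ds.$$
Multiply by $k_\gamma\phi(t)$ and integrate in space and time. The first term contributes
$$-\frac{\pi A}2\int\chi_L(b_-+b_+)\Big(\int_0^{T^*}k_\gamma\phi\,dt\Big)^2dy\le0.$$
After an integration by parts, the transport term is at most $C\|V\|_{L^1_tL^\infty(\Sigma)}\sup_t\|\phi\|_2^2\preceq\kappa^{10}$. Hence
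$$\int_0^{T^*}|\phi|_*^2dt\preceq\kappa^{10}+\kappa^5\int_0^{T^*}|\phi|_*dt,\qquad\text{so}\qquad\int_0^{T^*}|\phi|_*dt\preceq\kappa^5.$$
By Lemma \ref{layer}(b), $\|\phi^0\|_2+\|V\cdot\nabla\bar\theta\|_{L^1_tL^2}\preceq\kappa^5$. Therefore $\|\phi(t)\|_2\preceq\kappa^5$. Thus $2=\Xi(T^*)=T^*+o(1)$.
\end{proof}

\subsection{The response of one layer}
We keep this solution. Let $\tilde\theta_n^0=\theta_n^0$ for $n<n_1$, and $\tilde\theta^0_{n_1}(x)=\theta^0_{n_1}(x_1,-x_2)$. Let $(\tilde v,\tilde\theta)$ be the regular solution with data
$$\tilde\theta^0=\sum_n\tilde\theta_n^0,\qquad\tilde v^0=\cK(\tilde\theta^0-\theta^0).$$
Here $\tilde v^0\in L^2$ because $\tilde\theta^0-\theta^0$ has zero mean. Let $\tilde\theta_n$ be $\tilde\theta_n^0$ transported by $\tilde v$, and set
$$\rho_n=\tilde\theta_n-\theta_n,\qquad w=\tilde v-v=\zeta+\sum_n\cK\rho_n,\qquad d(t)=6H_{n_1}\ell_{n_1}+\int_0^t\|w\|_\infty ds.$$
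Each $\rho_n$ has zero mean and is even in $x_1$. By \eqref{size} and Proposition \ref{Lr}, Proposition \ref{zeta} applies to $\zeta$.

By \eqref{Q1} and Gronwall's lemma, the flows satisfy
\begin{equation}\label{lag}
\int\rho_nh\,dx=\int\theta_n^0\,(h\circ\tilde X-h\circ X)\,dx,\qquad|\tilde X-X|\le2d.
\end{equation}
For $n=n_1$, this holds on $\supp\theta^0_{n_1}$ with $\tilde X$ composed with the reflection. From \eqref{Kinf}, \eqref{Q2}, and \eqref{lag} combined with \eqref{max} and duality, we get
\begin{equation}\label{crude}
\begin{gathered}
\|\theta_n^0\|_p\le\ell_n^{2/p-0.001},\qquad\|\cK\theta_n\|_\infty+\|\cK\tilde\theta_n\|_\infty\le\ell_n^{0.999},\qquad\|\rho_n\|_\infty\preceq d/\ell_n,\\
\|\rho_n\|_1\le\ell_n^{0.999}d,\qquad\|\rho_n\|_{-1,p}\lesssim\ell_n^{2/p-0.001}d\quad(1<p<\infty).
\end{gathered}
\end{equation}

Set $T_{n_1}=0$, and $T_n=\sup\{t\le1:\ d(t)\le\kappa_n\ell_n\}$ for $n<n_1$. Then $T_{n+1}\le T_n$. Let $\varrho_n$, $W_n$ and $f_n$ be the expressions in the frame $n$ of $\rho_n$, $w$ and $w-\cK\rho_n$. For $n<n_1$ and $t\le T_n$, the function $\varrho_n$ is supported in $\Sigma_n^*$, and
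\begin{equation}\label{rho}
\begin{gathered}
\partial_t\varrho+(V+W)\cdot\nabla\varrho=-W\cdot\nabla\vartheta,\qquad\varrho(0)=0,\\
W=\cK_\gamma\varrho+f,\qquad\|V+W\|_{L^1_tL^\infty(\Sigma)}\preceq\kappa.
\end{gathered}
\end{equation}

A vertical dipole at $c_{n+1}$ produces in the frame $n$ the field
$$F(t,y)=-G^{-1}\partial_2K\big(Gy-(c_{n+1}-c_n)/\ell_n\big).$$
It satisfies $|F|\lesssim|y|^{-2}$ for $|y|\ge\frac12$. Since $\partial_2K_2=x_2(2x_1^2-x_2^2)/(2\pi|x|^5)$, we have $F_2\le-c$ on $\supp\psi$. Hence $\la F_2,\psi\ra\ge c>0$.

\begin{prop}\label{resp}
Let $n<n_1$ and let $\delta\ge0$ be a bounded measurable function of time. Set $J=\la\varrho,k_\gamma\psi\ra$ and
$$I(t)=A\int_0^te^{A(t-s)}\delta\,ds,\qquad R(t)=\int_0^te^{A(t-s)}\|f-\delta F\|_{L^2(\Sigma^*)}ds.$$
Then on $[0,T_n]$ we have $\|\varrho\|_2\preceq I+R$ and $J\ge cI-N^CR$, with $c>0$ absolute.
\end{prop}

\begin{proof}
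Let $P(t)=\sup_{s\le t}e^{A(t-s)}|\varrho(s)|_*$ and $M=P+I+R$. By \eqref{rho} and Lemma \ref{layer}(b),
\begin{equation}\label{M}
\|\varrho(t)\|_2\preceq\int_0^te^{A(t-s)}\|W\|_{L^2(\Sigma^*)}ds\preceq M(t).
\end{equation}
For a test function $h$, equation \eqref{rho} gives
$$\la\partial_t\varrho,h\ra=-\int\partial_2\bar\theta\,(k_\gamma\varrho+\delta F_2)h+\mathcal E(h),$$
$$\mathcal E(h)=-\int\partial_2\bar\theta\,(f-\delta F)_2h-\int\partial_1\bar\theta\,W_1h+\int\big(\phi W+\varrho(V+W)\big)\cdot\nabla h.$$
By \eqref{Q2},
\begin{align*}
|\mathcal E(h)|\preceq{}&\|f-\delta F\|_{L^2(\Sigma^*)}\|h\|_{L^2(\Sigma)}\\
&+\big(\kappa\|W\|_{L^2(\Sigma^*)}+\|V+W\|_{L^\infty(\Sigma)}\|\varrho\|_2\big)\big(\|h\|_{L^2(\Sigma)}+\|\nabla h\|_2\big).
\end{align*}

Take first $h=k_\gamma\varrho$. We have $-\partial_2\bar\theta\le\pi Ab_-$ and $\int|g'|=2\pi A$. Also $\|F(\cdot,y_2)\|_{L^2(\RR)}\lesssim1$ for $y_2\in\supp g'$. So Lemma \ref{layer}(a) gives
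$$\frac12\frac d{dt}|\varrho|_*^2\le(A+C|\dot\gamma|)|\varrho|_*^2+CA\delta|\varrho|_*+|\mathcal E(k_\gamma\varrho)|.$$
Integrating with the weight $e^{2A(t-s)}$, we find
$$P^2\le o(1)P^2+CPI+N^C(PR+\kappa M^2).$$
Thus $M\le CI+N^CR$, and \eqref{M} gives the first claim.

Take next $h=k_\gamma\psi$. By Lemma \ref{layer}(a), (d),
$$\dot J\ge AJ+cA\delta-o(1)(|\varrho|_*+\delta)-C|\dot\gamma||\varrho|_*-|\mathcal E(k_\gamma\psi)|.$$
Hence $J\ge cI-o(1)M-N^CR$, which gives the second claim.
\end{proof}

\subsection{The cascade}

\begin{prop}\label{casc}
For $n_0\le n\le n_1$:
\begin{enumerate}
\item[(i)] $T_n\le28\sum_{m\ge n}\tau_m$;
\item[(ii)] $d(t)/\ell_n+|\varrho_n(t)|_*\le e^{A_{n-1}(t-T_n)}$ for $0\le t<T_n$;
\item[(iii)] $\int y_2\varrho_n(0)\,dy+\int_0^{T_n}|\varrho_n|_*^2dt\ge\kappa_n^3$, and the first integral is nonnegative.
\end{enumerate}
\end{prop}

\begin{proof}
We argue by downward induction. For $n=n_1$, only (iii) needs proof. We have
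$$-\int y_2g\,dy_2=\frac12\int(y_2+1)^2g'\,dy_2\ge AH^2,\qquad\Big|\int y_2\phi^0dy\Big|\lesssim L/H.$$
Hence $\int y_2\varrho(0)\,dy=-2\int y_2\vartheta(0)\,dy\ge1$.

Let $n<n_1$, and assume the result for $n+1$. We omit the index $n$, write $T'=T_{n+1}$, and work on $[0,T]$ with $T=T_n$. Set
$$E(t)=e^{A(t-T')},\qquad\mathsf e=\min(1,E),\qquad\bar d=d/\ell\le\kappa,$$
$$Z(t)=\max_{m\le n}\,\sup_{s\le t}e^{A(t-s)}(\ell_m/\ell)^{5/2}\|\varrho_m(s)\|_2,\qquad\eta=\ell^{27.1}\mathsf e+\ell Z.$$
The functions $\eta$ and $e^{-At}Z$ are nondecreasing. For $m\le n$,
\begin{equation}\label{rm}
\|\rho_m\|_2=\ell_m\|\varrho_m\|_2\le\ell^{5/2}\ell_m^{-3/2}Z.
\end{equation}
In both solutions, the layers of index greater than $n$ lie in a ball centred at $c_{n+1}$ of radius $C(\ell^{9.99}+d)$. This ball is at distance at least $\ell_m/4$ from $\Omega_m^*$ for every $m\le n$.

$\bullet$ \emph{Estimates of $d$ and $\zeta$.} We use Proposition \ref{zeta}, \eqref{crude}, \eqref{rm}, and \eqref{Kinf} with $r=\ell^2$:
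\begin{equation}\label{w}
\|\zeta\|_\infty\le o(1)d,\qquad\sum_{m>n}\|\cK\rho_m\|_\infty\lesssim\ell^{9.99},\qquad\sum_{m\le n}\|\cK\rho_m\|_\infty\lesssim\ell^{0.9}d+N\ell Z.
\end{equation}
For $t<T'$ we use (ii) at rank $n+1$. For $t\ge T'$ we integrate \eqref{w}, starting from $d(T')\le\ell^{9.99}$. In both cases
\begin{equation}\label{d}
\bar d\lesssim\ell^{8.99}\mathsf e+N\int_0^tZ\,ds.
\end{equation}
Distinguishing which of these two terms is larger, we deduce
\begin{equation}\label{eta}
\ell^{17.9}\,\bar d\,(\ell^{0.4}+\bar d^{1/2})\le\eta.
\end{equation}
For $m\le n$, Poincar\'e's inequality and duality give $\|\rho_m\|_{-1,p_0}\lesssim(L_m\ell_m)^{1.99}\|\rho_m\|_2$. By \eqref{crude}, $\sum_{m>n}\|\rho_m\|_{-1,p_0}\lesssim\ell^{20.89}\bar d$. So Proposition \ref{zeta}, \eqref{rm} and \eqref{eta} yield
\begin{equation}\label{z2}
\|\zeta\|_2\le\ell^{5/2}(Z+\eta).
\end{equation}

$\bullet$ \emph{The sign of the dipole.} Let $D=\int x_2\rho_{n+1}dx$. Recall that $k_0$ is the vertical component of $\cK$ and is symmetric. Differentiating $D$, we get
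\begin{align*}
\dot D={}&\int(\rho_{n+1}+2\theta_{n+1})k_0\rho_{n+1}+\int\rho_{n+1}(U_{n+1})_2+\int\tilde\theta_{n+1}\Big(\zeta_2+\sum_{m\le n}k_0\rho_m\Big)\\
&+\sum_{m>n+1}\int\big(\rho_{n+1}k_0\theta_m+\rho_mk_0\tilde\theta_{n+1}\big).
\end{align*}
By \eqref{lag} and Taylor's formula at $c_{n+1}$, the second integral equals
$$\dot\gamma_{n+1}D+O\big(\ell^{19.99}d\,(\ell^{9.99}+d)^{1/2}\|\nabla U_{n+1}\|_{\dot C^{1/2}}\big).$$
By \eqref{crude} and \eqref{w}, the terms after it are
$$O\big(\ell^{9.99}\|\zeta\|_2+\ell^{19.99}(\ell^{0.9}d+N\ell Z)+\ell^{99}d\big).$$
Let $h=1+\ell^{1/2}\|\nabla U_{n+1}\|_{\dot C^{1/2}}$, so that $\int_0^1h\le2$. Using \eqref{eta} and \eqref{z2}, and writing the first integral in the frame $n+1$, we obtain
$$\frac d{dt}\big(e^{-\gamma_{n+1}}D\big)\ge\ell^{30}\big(|\varrho_{n+1}|_*^2-2|\vartheta_{n+1}|_*|\varrho_{n+1}|_*\big)-Ch\ell^3\eta.$$
For $a,b\ge0$ we have $a^2-2ab\ge\frac12a^2-2b\min(a,b)$. Here $b=|\vartheta_{n+1}|_*\preceq\kappa_{n+1}^4$, and $\min(a,b)\le\mathsf e$ by (ii). Define
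$$\sigma=\tfrac14\ell^{27}\kappa_{n+1}^3=\tfrac14\ell^{27.0003},\qquad\delta=\max\big(D/\ell^3,\ \sigma\mathbf 1_{t\ge T'}\big)\geq0.$$
Integrating in time and using (iii) at rank $n+1$, we conclude that
\begin{equation}\label{delta}
0\le\delta-D/\ell^3\lesssim\kappa\sigma\mathsf e+\eta.
\end{equation}

$\bullet$ \emph{The forces on the layers $m\le n$.} Let $x\in\Omega_m^*$. By \eqref{lag}, Taylor's formula and $\int x_1\rho_{n+1}=0$,
$$\Big|\sum_{k>n}\cK\rho_k(x)+D\,\partial_2K(x-c_{n+1})\Big|\lesssim\frac{\ell^{19.99}d\,(\ell^{9.99}+d)}{\ell_m^3}+\frac{\ell^{199}d}{\ell_m^2}\lesssim\frac{\ell^3\eta}{\ell_m^2}.$$
For $k\le n$, $k\ne m$, the separation of the supports and $\int\rho_k=0$ give
$$|\cK\rho_k(x)|\le L_k^2\min(1,\ell_k/\ell_m)^2\|\rho_k\|_2.$$
In the frame $m$, the $L^2(\Sigma_m^*)$ norm of a field $a$ is at most $L_m\ell_m^{-1}\|a\|_{L^\infty(\Omega_m^*)}$, and also at most $2\ell_m^{-2}\|a\|_{L^2(\Omega_m^*)}$. Up to constants, the contributions to $(\ell_m/\ell)^{5/2}\|f_m\|_{L^2(\Sigma_m^*)}$ are therefore bounded as follows:
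\begin{itemize}
\item[--] the dipole, by $(\ell/\ell_m)^{1/2}|D|/\ell^3$;
\item[--] the remainder from the layers $k>n$, by $L_m(\ell/\ell_m)^{1/2}\eta$;
\item[--] the field $\zeta$, by $\ell_m^{1/2}(Z+\eta)$;
\item[--] the layers $k\le n$, $k\neq m$, by $\sum_{k}L_mL_k^2\min(\ell_m/\ell_k,\ell_k/\ell_m)^{1/2}Z\le\ell_m^{0.4}Z$.
\end{itemize}
Since $L\eta\le\kappa\sigma\mathsf e+\ell^{0.9}Z$, these bounds and \eqref{delta} give
\begin{align*}
\|f_n-\delta F\|_{L^2(\Sigma^*)}&\lesssim\kappa\sigma\mathsf e+\ell^{0.4}Z,\\
(\ell_m/\ell)^{5/2}\|f_m\|_{L^2(\Sigma_m^*)}&\lesssim\ell_m^{0.4}(Z+\delta+\kappa\sigma\mathsf e)\qquad(m<n).
\end{align*}

$\bullet$ \emph{Growth of the layer $n$.} Apply Proposition \ref{resp} to the layer $n$ with this $\delta$, and to the layers $m<n$ with $\delta$ replaced by $0$. Since $A_m\le A$, we get
$$R\lesssim\kappa\sigma E+\ell^{0.4}Z,\qquad Z\le N^C(I+\sigma E)+o(1)Z.$$
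Hence
\begin{equation}\label{ZR}
Z\preceq I+\sigma E,\qquad R\preceq\kappa(I+\sigma E).
\end{equation}
By \eqref{lag}, $|D|\le2\ell^{19.99}d$. So \eqref{d} gives $\delta\le\ell^{26}\mathsf e+\ell Z$, and \eqref{ZR} then gives $Z\le\ell^{25}E$. Consequently $\bar d\le\ell^8<\kappa$ up to the time $T''=T'+1/A<1$. In particular $T>T''$.

On $[T'',T]$ we have $I\ge\sigma(E-1)\ge\sigma E/2$. By \eqref{ZR} and Proposition \ref{resp}, $J\gtrsim I$ there. With Lemma \ref{layer}(d) and \eqref{crude}, we obtain on $[T'',T]$
\begin{equation}\label{fin}
\sigma E+Z\preceq J,\qquad J\lesssim|\varrho|_*,\qquad J\preceq\|\varrho\|_\infty\preceq\kappa.
\end{equation}
Thus $E(T)\le\ell^{-28}$, that is, $T\le T'+28\tau_n$. This is (i).

In particular $T<1$, so $\bar d(T)=\kappa$. By \eqref{d} and \eqref{fin},
$$\kappa\preceq\ell^8+\int_{T''}^T|\varrho|_*dt.$$
The Cauchy--Schwarz inequality gives (iii).

Finally, by Lemma \ref{layer}(b) and \eqref{fin},
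$$|\varrho(t)|_*\preceq Z(t)\le e^{A(t-T)}Z(T)\preceq\kappa e^{A(t-T)}.$$
Since $A_{n-1}\le A/5$,
$$\mathsf e(t)\le e^{A_{n-1}(t-T')}\le\ell^{-28/5}e^{A_{n-1}(t-T)}.$$
These two bounds and \eqref{d} give (ii).
\end{proof}

\subsection{End of the proof}
Let $n_1\to\infty$. After a diagonal extraction, each $\phi_n^0$ converges in $C^1$. Since $\sum_nA_ne^{-N_n/r}<\infty$, the two initial temperatures converge in every $L^r$, $2\le r<\infty$, to the same compactly supported function $\theta^0$. By \eqref{size}, $\theta^0\in Y^\Theta$. By \eqref{crude}, $\tilde v^0=\cK\rho_{n_1}(0)\to0$ in $H^1$.

Proposition \ref{comp} yields, along a subsequence, two global solutions with data $(0,\theta^0)$. By Proposition \ref{Lr}, both belong to $L^\infty_{\rm loc}(\RR_+;W^{1,r}\times L^r)$ for $2\le r<\infty$. The same bounds show that the approximating velocities are uniformly bounded on $[0,1]$ and converge locally uniformly. By \eqref{Q1} and Fatou's lemma, the first limit satisfies $\nabla v\in L^1([0,1];L^\infty)$.

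Suppose that the two limits agree on $[0,T]$ for some $T\in]0,1]$. Fix $n\geq n_0$ with $28\sum_{m\ge n}\tau_m\le T$. Then $w\to0$ locally uniformly on $[0,T]\times\RR^2$. By \eqref{Q1}, $\tilde X-X\to0$ locally uniformly as well. The functions $\theta_n$ are uniformly Lipschitz, and $\theta_n,\tilde\theta_n$ have uniformly bounded supports. Hence $\sup_{t\le T}\|\rho_n\|_2\to0$. By Lemma \ref{layer}(b), this contradicts (i) and (iii) of Proposition \ref{casc}. Theorem \ref{T2} is proved.

\section*{Appendix: some technical lemmas}

\begin{proof}[Proof of Lemma \ref{env}]
The sequence $a_k=2^{-k}f_0^*(4^{-k})$ belongs to $\ell^2(\mathbb Z)$. Write $f=\sum_kf_k$, where $f_k$ is the restriction of $f$ to $\{f^*(4^{1-k})<|f|\le f^*(4^{-k})\}$. This set has measure at most $4^{1-k}$, and $|f_k|\le2^ka_k$. We use the $L^r$ norm of $f_k$ for $k\le q$, and Bernstein's inequality from $L^1$ for $k>q$:
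$$2^{-q(1-2/r)}\|S_qf\|_r\lesssim\sum_{k\le q}2^{(k-q)/3}a_k+\sum_{k>q}2^{q-k}a_k.$$
The right-hand side belongs to $\ell^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{layer}]
The substitution $\xi_2=e^{2\gamma}|\xi_1|\tau$ gives
\begin{equation*}
\frac1{2\pi}\int k_\gamma(\xi)e^{i\xi_2s}d\xi_2=\frac1\pi\,\mu(e^{2\gamma}|\xi_1|s),\qquad\mu(r)=\frac12\int\frac{e^{ir\tau}\,d\tau}{(1+\tau^2)^{3/2}}.
\end{equation*}
Here $\mu(0)=1$, $|\mu(r)-1|\le|r|$ and $\mu\in L^2(\RR)$.

(a) Apply the Cauchy--Schwarz inequality in $\xi_2$ with the weight $k_\gamma(\xi)$, and use $\mu(0)=1$. The second claim follows from $|\partial_\gamma k_\gamma(\xi)|\le4k_\gamma(\xi)$.

(b) Let $u=\cK_\gamma f$, so that $\|u\|_{\dot H^{1/2}}\lesssim|f|_*$. The frequencies $|\xi|\ge1$ are bounded in $L^2$ by $C|f|_*$. The frequencies $|\xi|\le1/L$ are bounded in $L^\infty$ by $CL^{-1/2}|f|_*$. Each of the $O(\log L)$ remaining dyadic blocks is bounded in $L^\infty_{y_2}L^2_{y_1}$ by $C|f|_*$. Hence
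$$\|u\|_{L^2(\Sigma)}\lesssim H^{1/2}\log L\,|f|_*\preceq|f|_*.$$
If $\supp f\subset\Sigma$, then $|f|_*^2\le\|f\|_2\|u\|_{L^2(\Sigma)}$, which gives the second claim.

(c) Since $\int g=0$, the function $g$ has a compactly supported primitive $g_1$. Let $h=\chi_L'(y_1)g_1(y_2)$. Then $\partial_1\bar\theta=\partial_2h$, so $|\widehat{\cK_\gamma\bar\theta}|\lesssim|\xi|^{-1}|\hat h|$. Therefore
$$\|\cK_\gamma\bar\theta\|_{\dot H^{1/2}\cap\dot H^4}\lesssim\|h\|_{4/3}+\|h\|_{H^3}\preceq L^{-1/4}=\kappa^5.$$
This norm controls both quantities in (c).

(d) By (a), $|\psi|_*^2\le\pi^{-1/2}\|\psi_0\|_2|\psi|_*$. The kernel of $k_\gamma$ is $O(|y|^{-1})$, so $\|k_\gamma\psi\|_{L^1(\Sigma)}\lesssim H\log L\preceq1$. Also $\|\nabla k_\gamma\psi\|_2\lesssim\|\psi\|_2\preceq1$.

The Fourier transform of $\pi k_\gamma\psi$ in $y_1$ is
$$\hat\psi_0(\xi_1)\int\mu\big(e^{2\gamma}|\xi_1|(y_2-s)\big)b_-(s)\,ds.$$
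Hence $\|\pi k_\gamma\psi(\cdot,y_2)-\psi_0\|_{L^2(\RR)}\lesssim H^{-1}$ for $y_2\in\supp b_-$, and $\|k_\gamma\psi(\cdot,y_2)\|_{L^2(\RR)}\lesssim H^{-1/2}$ for $y_2\in\supp b_+$. Since $\chi_L\psi_0=\psi_0$,
$$\partial_2\bar\theta\,k_\gamma\psi+A\psi=A\chi_L\big(b_+\pi k_\gamma\psi-b_-(\pi k_\gamma\psi-\psi_0)\big).$$
The integral in (d) is therefore $O(AH^{-1/2})=O(N^{-1/2})$.
\end{proof}

\end{document}
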